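\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{H\"older continuity for the parabolic $p$-Laplacian system with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a De Giorgi--Nash--DiBenedetto theorem for the vectorial problem
$$u_t-\dv(a(x,t)|\nabla u|^{p-2}\nabla u)=\dv(|F|^{p-2}F)+f\quad\text{in }\Omega\times(0,T)\subset\R^{n+1},$$
where $a$ is only measurable and uniformly elliptic, $p\ne2$, and $F\in L^q$ with $q>n+p$. Bounded weak solutions are H\"older continuous if
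$$\frac{2n}{n+1}<p<\frac{2n}{n-1}\qquad\text{or}\qquad p\ge n .$$
For $n\le3$ this covers the whole range $p>\frac{2n}{n+1}$. The term $f$ may grow like $|\nabla u|^p$, under the smallness condition that is optimal for $p=2$. We also treat the Cauchy--Dirichlet problem in Lipschitz domains.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain and $\Omega_T=\Omega\times(0,T)$. We study maps $u:\Omega_T\to\R^N$ that solve
\begin{equation}\label{e1}
u_t-\dv(a(x,t)|\nabla u|^{p-2}\nabla u)=\dv(|F|^{p-2}F)+f\qquad\text{in }\Omega_T .
\end{equation}
The coefficient $a$ is a measurable symmetric $n\times n$ matrix, acting on the gradient of each component $u^i$, with
\begin{equation}\label{cona}
\Lambda^{-1}I\le a(x,t)\le\Lambda I .
\end{equation}
The term $f$ has natural growth: for a constant $b\ge0$ and a function $g\ge0$,
\begin{equation}\label{conf}
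|f|\le b\,\mathcal E+g,\qquad \mathcal E:=|\nabla u|^{p-2}\sum_{i=1}^Na\nabla u^i\cdot\nabla u^i .
\end{equation}
We always assume that $F\in L^q(\Omega_T)$ and $g\in L^{q/p}(\Omega_T)$ with $n+p<q<\infty$, as in the scalar theory. A weak solution is a map $u\in C([0,T];L^2(\Omega,\R^N))\cap L^p(0,T;W^{1,p}(\Omega,\R^N))$ such that
$$\int_{\Omega_T}\big(u\cdot\phi_t-a|\nabla u|^{p-2}\nabla u:\nabla\phi-|F|^{p-2}F:\nabla\phi+f\cdot\phi\big)\,dxdt=0$$
for every $\phi\in C_c^1(\Omega_T,\R^N)$.

For scalar $a$ and $f=0$, the Calder\'on--Zygmund theory of \eqref{e1} is due to Acerbi and Mingione \cite{AM} when $p>\frac{2n}{n+2}$, and to Chen, Nguyen and Zhao \cite{CNZ} for smaller $p$. It requires $a$ to have small mean oscillation, because the solution is compared with solutions of a system with frozen coefficients. Here we drop every such assumption and ask the first question of regularity theory: is $u$ continuous?

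We begin with what is known for $p=2$. If $f=0$, the system decouples and the theorems of De Giorgi \cite{DG1} and Nash \cite{Nash} apply. For natural growth, H\"older continuity under the optimal condition $b\sup|u|<1$ was proved by Wiegner \cite{Wie} and by Hildebrandt and Widman \cite{HW} in the elliptic case, and by Giaquinta and Struwe \cite{GS} in the parabolic case. Caffarelli \cite{Caf} gave a geometric proof. Some structure is needed: general linear systems have discontinuous solutions \cite{DG2}, and in the parabolic case this happens already in the plane \cite{Moo}.

For $p\ne2$ and a single equation, H\"older continuity was obtained by DiBenedetto \cite{DB86} for $p>2$ and by Chen and DiBenedetto \cite{CD} for $p<2$. For systems with constant coefficients, the gradient is H\"older continuous by the work of Uhlenbeck \cite{Uhl} and of DiBenedetto and Friedman \cite{DF}; see \cite{LZ} for recent estimates with forcing terms. For systems with measurable coefficients one has local boundedness under a structure condition \cite[Chapter VIII]{DB} and a small gain of integrability for the gradient \cite{KL}. Versions of both for $p\le\frac{2n}{n+2}$ appear in \cite{BDGL}. In the elliptic case, vectorial forms of De Giorgi's method give boundedness and convex hull properties \cite{BDNS}, and they give H\"older continuity for certain integrands whose leading part splits over the components \cite{CFLM}.

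We know of no H\"older estimate for \eqref{e1} with $p\ne2$, $N\ge2$ and arbitrary measurable coefficients. The difficulty is that a scalar function of $u$ diffuses at the rate $|\nabla u|^{p-2}$, which its own gradient does not control. Such a function therefore need not satisfy the energy inequalities of the scalar theory. Even $p>n$ is not covered by Morrey's embedding, which gives no uniformity in time. In this paper we prove H\"older continuity for $p\neq2$ such that
\begin{equation}\label{conp}
\frac{2n}{n+1}<p<\frac{2n}{n-1}\qquad\text{or}\qquad p\ge n .
\end{equation}

Our notation is as follows. The \emph{data} are $n,N,p,q,\Lambda,b$, and $X\lesssim Y$ stands for $X\le CY$ with $C$ depending only on the data. Open balls in $\R^n$ are denoted by $B_r$ and closed balls in $\R^N$ by $\BB_r$. They are centered at the origin unless stated otherwise. We set
$$Q^M_r(x,t)=B_r(x)\times(t-M^{2-p}r^p,t),\qquad Q_r(t)=Q_r^1(0,t),\qquad Q_r=Q_r(0),$$
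and $p'=\frac p{p-1}$, $H=|F|+g^{1/p}$. Our first result says that the range of a solution shrinks.

\begin{theorem}\label{thm0}
Let $p\ne2$ satisfy \eqref{conp} and let $b<1$. There exist $\gamma,\kappa,\delta_0\in(0,1)$, depending only on the data, with the following property. If $u$ is a weak solution of \eqref{e1}--\eqref{conf} in $Q_1$ with $|u|\le1$ and $\|H\|_{L^q(Q_1)}\le\delta_0$, then for some $m\in\R^N$
$$|u-m|\le\kappa\qquad\text{a.e. in }Q_\gamma .$$
\end{theorem}

By iteration we obtain the main result.

\begin{theorem}\label{thm1}
Let $p\ne2$ satisfy \eqref{conp}, and let $u$ be a weak solution of \eqref{e1}--\eqref{conf} with values in a ball of radius $M>0$, where $bM<1$. Then $u$ is locally H\"older continuous in $\Omega_T$. If $Q=Q_R^M(x_0,t_0)\subset\Omega_T$ and $0<r\le R$, then
$$\osc_{Q^M_r(x_0,t_0)}u\le C\Big(\frac rR\Big)^{\alpha}\left[M+R\Big(\fint_Q|F|^q\Big)^{\frac1q}+RM^{\frac1p}\Big(\fint_Qg^{\frac qp}\Big)^{\frac1q}\right],$$
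where $C$ and $\alpha\in(0,1)$ depend only on $n,N,p,q,\Lambda$ and $bM$.
\end{theorem}

\begin{remark}
Apart from the classical exponent $p=2$, the theorem covers all $p>\frac43$ if $n=2$ and all $p>\frac32$ if $n=3$. Our argument does not reach $p\le\frac{2n}{n+1}$, nor $\frac{2n}{n-1}\le p<n$ when $n\ge4$, and we do not claim that \eqref{conp} is optimal.
\end{remark}

\begin{remark}
The condition $bM<1$ is sharp when $p<n$. The discontinuous map $x/|x|$ is a stationary weak solution of the $p$-harmonic flow into a sphere,
$$u_t-\dv(|\nabla u|^{p-2}\nabla u)=|\nabla u|^pu,\qquad |u|=1,$$
and here $b=M=1$. On the other hand, the part $\{z_N\ge s\}$ of the unit sphere, $0<s<1$, lies in a ball of radius $\sqrt{1-s^2}$. So in the range \eqref{conp} every weak $p$-harmonic flow with values in a compact subset of an open hemisphere is locally H\"older continuous.
\end{remark}

\begin{remark}
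Letting $R\to\infty$ gives a Liouville theorem: if $F=0$ and $g=0$, a solution in $\R^n\times(-\infty,0)$ with values in a ball of radius $M$, $bM<1$, is constant.

The theorem also extends the Calder\'on--Zygmund estimate to coefficients that depend on the solution. By \cite{AM}, if $p>\frac{2n}{n+2}$, $f=0$ and $a$ is scalar and continuous, then $F\in L^q$ implies $\nabla u\in L^q_{\rm loc}$ for $q\ge p$. Under \eqref{conp} and for $q>n+p$, the same now follows for bounded solutions when $a=a(x,t,u)$ is continuous.
\end{remark}

For the Cauchy--Dirichlet problem considered in \cite{CNZ}, boundedness need not be assumed and the result is global.

\begin{theorem}\label{thm2}
Let $\Omega$ be a Lipschitz domain and let $p\ne2$ satisfy \eqref{conp}. If $u$ is a weak solution of \eqref{e1}--\eqref{cona} with $f=0$ that vanishes on the parabolic boundary of $\Omega_T$, then $u$ is H\"older continuous on $\overline\Omega\times[0,T]$.
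\end{theorem}

Let us describe the proof. As in \cite{Caf}, we shrink the set of values of $u$ by means of convex functions. We cut off one cap of this set at a time. A cap of depth $\eps$ and diameter $A\eps$ can be removed by De Giorgi's iteration if $u$ visits it with frequency at most a small multiple of $A^{-\theta}$, where $\theta=n|p-2|/p$ (Lemma \ref{degiorgi}). When $\theta<1$, averaging over all caps shows that either such a cap exists or the set of values has a corner (Lemma \ref{convex}). This step is in the spirit of the cap coverings of B\'ar\'any and Larman \cite{BL}. At a corner we construct a supersolution that controls the full gradient $\nabla u$, and the tools of the scalar theory become available: intrinsic scaling, logarithmic estimates \cite{DB}, and local conservation of mass \cite{DH}. For $p>2$ we also show that a cap which is absent at one time contains a smaller cap which stays absent for as long as we wish (Lemma \ref{persist}). This lets us choose the time at which the cap is removed, and it is the key to the case $p\ge n$.

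Section 2 contains the proof of Theorem \ref{thm0}. Theorems \ref{thm1} and \ref{thm2} are deduced from it in Section 3.

\section{Proof of Theorem \ref{thm0}}

Until the end of the proof of Proposition \ref{prop}, $u$ is a weak solution in $Q_R$ with $b<1$ and $\|H\|_{L^q(Q_R)}\le\delta_0\le1$, and $u$ takes its values in a compact set $S\subset\BB_1$. The radius $R\ge3$ will depend only on the data and is taken so large that $Q_R$ contains all cylinders used below. The number $\delta_0$ is chosen last. We write $o(1)$ for a quantity that tends to zero with $\delta_0$, uniformly in $u$ and $S$, when all other parameters are fixed. Put
$$\sigma=\frac{1-b}8,\qquad\theta=\frac{n|p-2|}p,\qquad 1+\chi=\Big(1-\frac pq\Big)\Big(1+\frac pn\Big).$$
Then $\chi>0$, and the first range in \eqref{conp} is exactly $\theta<1$. For $r\le1$ the change of variables
\begin{equation}\label{scale}
(x,t)\mapsto(rx,t_0+r^pt)
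\end{equation}
preserves the structure of the system and the set $S$. It multiplies $\|H\|_{L^q}$ by $r^{1-(n+p)/q}\le1$.

Let $w=|\nabla u|^{p-2}$, with $w=0$ where $\nabla u=0$. Let $\Phi$ be of class $C^2$ near $S$, and let $\eta$ be a cutoff function, that is, a Lipschitz function with $0\le\eta\le1$ and compact support in space. Testing with $\eta^p\Phi'(u)$, which is justified by Steklov averages, gives for all $t_1<t_2$
\begin{equation}\label{chain}
\begin{split}
\int\Phi(u)\eta^p\,dx\Big|_{t_1}^{t_2}&+\iint\Big(\sum_{i,j}\Phi_{ij}(u)\,wa\nabla u^i\cdot\nabla u^j-f\cdot\Phi'(u)\Big)\eta^p\\
&=\iint\Big(\Phi(u)\,\partial_t\eta^p-wa\nabla(\Phi(u))\cdot\nabla\eta^p-|F|^{p-2}F:\nabla(\eta^p\Phi'(u))\Big).
\end{split}
\end{equation}

\subsection{Estimates on caps}

For $c\in\R^N$ and $\eps>0$ define
$$h(c)=\max_{z\in S}|z-c|^2,\qquad\psi_c(z)=h(c)-|z-c|^2,\qquad K(c,\eps)=\{z\in S:\psi_c(z)\le\eps\}.$$
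Thus $\psi_c\ge0$ on $S$. We call $K(c,\eps)$ a \emph{cap}. A triple $(c,\eps,A)$ is \emph{admissible} if
$$c\in\BB_{2\sigma},\qquad0<\eps\le1,\qquad1\le A\le3/\eps,\qquad\diam K(c,\eps)\le A\eps .$$
Its intrinsic time is
$$\tau=\eps^{2-p}\quad\text{if }p<2,\qquad\qquad\tau=(A\eps)^{2-p}\quad\text{if }p>2 .$$
Given an admissible triple, fix $z_0\in K=K(c,\eps)$ and let
$$v(z)=1-\frac{\psi_c(z)}\eps+\sigma\frac{|z-z_0|^2}{(A\eps)^2},\qquad y_k=(v(u)-k)_+\mathbf 1_{\{u\in K\}},\qquad \tfrac12\le k\le\tfrac34 .$$
Note that $0\le y_k\le1$. We fix $s=2+p'$. Constants written $C(\eps)$ depend on the data and on a lower bound for $\eps$.

\begin{lemma}\label{energy}
For $y=y_k$ and every cutoff function $\eta$,
$$\int y^s\eta^p\,dx\Big|_{t_1}^{t_2}+\frac1{CA^{|p-2|}\tau}\iint|\nabla y^s|^p\eta^p\le\iint_{\{y\eta>0\}}\Big(C|\eta_t|+\frac C\tau|\nabla\eta|^p+C(\eps)H^p\Big),$$
where $C$ depends only on the data.
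\end{lemma}

\begin{proof}
Let $\Phi=(v-k)_+^s$ on $\{\psi_c\le\eps\}$ and $\Phi=0$ elsewhere. At points of $S$ with $\psi_c=\eps$ we have $v\le\sigma<k$. Hence $\Phi$ is $C^2$ near $S$, and $\Phi(u)=y^s$. On $K$,
$$|v'|\le\frac{2(1+3\sigma)}\eps,\qquad v''=2\ell I,\qquad\text{where }\ \ell=\frac1\eps+\frac\sigma{(A\eps)^2}.$$
Since $b=1-8\sigma$, it follows that $2\ell-b|v'|\ge10\sigma\ell$. Therefore
$$\sum_{i,j}\Phi_{ij}(u)\,wa\nabla u^i\cdot\nabla u^j-b\,\mathcal E|\Phi'(u)|\gtrsim D:=y^{s-2}w|\nabla y|^2+\ell y^{s-1}|\nabla u|^p .$$
We claim that
\begin{equation}\label{two}
y^{s-1}w|\nabla y|\lesssim\tau^{-1/p}D^{1/p'},\qquad y^{s-1}|\nabla y|^p\lesssim A^{|p-2|}\tau D .
\end{equation}
We have $y\le1$, $|\nabla y|\le3|\nabla u|/\eps$ and $\ell^{-1}\lesssim(A\eps)^2$. With these bounds, \eqref{two} follows for $p<2$ from
$$w|\nabla y|=(w|\nabla y|^2)^{\frac1{p'}}\Big(\frac{|\nabla y|}{|\nabla u|}\Big)^{\frac{2-p}p},\qquad|\nabla y|^p=(w|\nabla y|^2)^{\frac p2}(|\nabla u|^p)^{\frac{2-p}2},$$
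and for $p>2$ from
$$w|\nabla y|=(w|\nabla y|^2)^{\frac12}(|\nabla u|^p)^{\frac{p-2}{2p}},\qquad|\nabla y|^p=w|\nabla y|^2\Big(\frac{|\nabla y|}{|\nabla u|}\Big)^{p-2}.$$

By the first inequality in \eqref{two} and Young's inequality, the term of \eqref{chain} containing $wa\nabla(\Phi(u))$ is at most a small multiple of $D\eta^p$ plus $C\tau^{-1}|\nabla\eta|^p$. Since $(s-2)p\ge s-1$ and $\ell\ge1$, we also have
$$|\Phi'(u)|\lesssim\eps^{-1},\qquad|\Phi''(u)||\nabla u|\lesssim\eps^{-2}y^{s-2}|\nabla u|\le\eps^{-2}D^{1/p}.$$
So the terms containing $F$ and $g$ are at most a small multiple of $D\eta^p$ plus $\tau^{-1}|\nabla\eta|^p+C(\eps)H^p$. All terms in \eqref{chain} vanish outside $\{y\eta>0\}$. We absorb the multiples of $D\eta^p$ and conclude with $|\nabla y^s|^p\lesssim y^{s-1}|\nabla y|^p$ and the second inequality in \eqref{two}.
\end{proof}

In the next lemma the power of $A$ is what matters.

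\begin{lemma}\label{degiorgi}
There is $\nu>0$, depending only on the data, such that the following holds. Let $(c,\eps,A)$ be admissible and let $\delta_0$ be small in terms of $\eps$. If
$$\big|\{u\in K(c,\eps)\}\cap(B_1\times(t_0-\tau,t_0))\big|\le\nu A^{-\theta}\tau,$$
then $\psi_c(u)\ge\eps/4$ a.e. in $B_{1/2}\times(t_0-\tau/2,t_0)$.
\end{lemma}

\begin{proof}
Set $r_j=\frac12+2^{-j-1}$, $k_j=\frac34-2^{-j-2}$, $U_j=B_{r_j}\times(t_0-r_j\tau,t_0)$ and
$$Y_j=\frac{A^\theta}\tau\big|\{y_{k_j}>0\}\cap U_j\big|,\qquad Z_j=Y_j+C(\eps)\delta_0^p\,Y_j^{1-p/q}.$$
Choose $\eta$ equal to $1$ on $U_{j+1}$ and vanishing on the parabolic boundary of $U_j$, with $|\nabla\eta|+\tau|\eta_t|\lesssim2^j$. For $W=y_{k_j}^s\eta^p$, Lemma \ref{energy} and H\"older's inequality give
\begin{equation}\label{supW}
\sup_t\int W\,dx+\frac1{A^{|p-2|}\tau}\iint_{U_j}|\nabla W|^p\lesssim2^{pj}A^{-\theta}Z_j .
\end{equation}
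We have $W\ge2^{-s(j+3)}$ on $\{y_{k_{j+1}}>0\}\cap U_{j+1}$. Integrate in time the Gagliardo--Nirenberg inequality
$$\int W^{p(n+1)/n}\,dx\lesssim\Big(\int|\nabla W|^p\,dx\Big)\Big(\int W\,dx\Big)^{p/n}.$$
Since $\theta p/n=|p-2|$, the powers of $A$ cancel and we obtain $Y_{j+1}\le C^{j+1}Z_j^{1+p/n}$. If $C(\eps)\delta_0^p\le1$, this yields
\begin{equation}\label{rec}
Y_{j+1}\le C^{j+1}Y_j^{1+\chi}\qquad\text{whenever }Y_j\le1,
\end{equation}
with $C$ depending only on the data. As $Y_0\le\nu$, we get $Y_j\to0$ for small $\nu$. Thus $y_{3/4}=0$ in the limit cylinder, which implies $\psi_c(u)\ge\eps/4$ there.
\end{proof}

In the degenerate case small caps evolve slowly. This has the following consequence, which holds for every $p>2$.

\begin{lemma}\label{persist}
Let $p>2$ and $\eps_1,T_1>0$. There is $\eps_2>0$, depending only on $\eps_1$, $T_1$ and the data, such that the following holds for small $\delta_0$. If $c\in\BB_\sigma$, $t_1\in[-T_1,0)$ and $\psi_c(u(\cdot,t_1))\ge\eps_1$ a.e. in $B_1$, then for some $c'\in\BB_{2\sigma}$
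$$\psi_{c'}(u)\ge\eps_2\qquad\text{a.e. in }B_{1/2}\times(t_1,0).$$
\end{lemma}

\begin{proof}
Take $z_0\in S$ with $\psi_c(z_0)=0$ and let $c'=c+\frac\sigma2(c-z_0)\in\BB_{2\sigma}$. Then
$$\psi_{c'}(z)=\Big(1+\frac\sigma2\Big)\psi_c(z)+\frac\sigma2|z-z_0|^2,$$
because the two sides differ by a constant and both have minimum $0$ on $S$. Let $\eps<\min\{\eps_1,\sigma\}$ and $A=(8/(\sigma\eps))^{1/2}$. The triple $(c',\eps,A)$ is admissible, and the associated functions $y_k$ vanish in $B_1$ at time $t_1$. Moreover, $\tau=(8\eps/\sigma)^{(2-p)/2}\to\infty$ as $\eps\to0$, and $A^\theta\lesssim\tau^{n/p}$.

We repeat the proof of Lemma \ref{degiorgi} with $U_j=B_{r_j}\times(t_1,0)$ and cutoff functions independent of time. Both \eqref{supW} and \eqref{rec} remain valid. Hence $Y_j\to0$ as soon as $Y_n\le\nu'$, for some $\nu'>0$ depending only on the data. The first term in \eqref{supW}, and the trivial bound for $|U_0|$, give in addition
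$$Y_{j+1}\le C^{j+1}\frac{T_1}\tau Z_j,\qquad Y_0\lesssim\tau^{n/p}\,\frac{T_1}\tau .$$
After $n$ steps we find $Y_n\le C\tau^{n/p}(T_1/\tau)^{n+1}+o(1)$. This is less than $\nu'$ if first $\eps$ and then $\delta_0$ are small. The lemma follows with $\eps_2=\eps/4$.
\end{proof}

There will be nothing to prove once $S$ lies in a ball of radius $\sqrt{1-\sigma^2}$. So we may work under the assumption
\begin{equation}\label{big}
h(c)\ge1-\sigma^2\qquad\text{for all }c\in\BB_\sigma .
\end{equation}
For $c\in\BB_\sigma$ the triple $(c,\sigma^2,3/\sigma^2)$ is admissible. Let $\tau_0\le1$ be its intrinsic time and put $\nu_0=\nu\tau_0(3/\sigma^2)^{-\theta}$. We call a cylinder $Q_r(t)$ with $r\le1$ \emph{flat} if, for some $z_0\in\BB_1$,
$$\big|\{|u-z_0|\ge\tfrac12\}\cap Q_r(t)\big|\le\nu_0r^{n+p}.$$

\begin{lemma}\label{flat}
Assume \eqref{big} and let $\delta_0$ be small. If $Q_r(t)$ is flat, then for some $c\in\BB_\sigma$ we have $\psi_c(u)\ge\sigma^2/4$ a.e. in $B_{r/2}\times(t-\tau_0r^p/2,t)$.
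\end{lemma}

\begin{proof}
Write $z_0=|z_0|e$ with $|e|=1$, and let $c=\sigma e$. Every $z\in K(c,\sigma^2)$ satisfies $|z-c|^2\ge1-2\sigma^2$. Since $|z|\le1$ and $\sigma\le\frac18$, this gives $z\cdot e\le\frac32\sigma$ and $|z|\ge\frac34$. Hence
$$|z-z_0|^2\ge|z|^2-3\sigma|z_0|+|z_0|^2\ge\tfrac9{16}-\tfrac94\sigma^2>\tfrac14 .$$
Lemma \ref{degiorgi} therefore applies after the scaling \eqref{scale}.
\end{proof}

\begin{lemma}\label{large}
Let $p\ge n$. There is $r_*>0$, depending only on the data, such that some cylinder $Q_r(t)\subset Q_1$ with $r\ge r_*$ is flat.
\end{lemma}

\begin{proof}
Formula \eqref{chain} with $\Phi(z)=|z|^2$, the condition $b<1$ and Young's inequality give
\begin{equation}\label{total}
\iint_{Q_1}(|\nabla u|^p+H^p)\lesssim1 .
\end{equation}
Fix $\lambda\le\frac12$ with $|B_\lambda|\le\nu_0/2$ and let $G=B_1\setminus\overline{B_\lambda}$. This set is connected since $n\ge2$. Choose $0\le\phi\in C_c^\infty(G)$ with $\int\phi=1$, and put
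$$m(t)=\int u(x,t)\phi(x)\,dx\in\BB_1,\qquad E=\int_{-1}^0\int_G(|\nabla u|^p+H^p).$$
The equation gives $|m(t)-m(0)|\lesssim E^{1/p'}+E$ for $-1\le t\le0$. By Poincar\'e's inequality,
$$\int_{-1}^0\int_G|u-m(0)|\lesssim E^{1/p}+E^{1/p'}+E .$$
So $Q_1$ is flat unless $E\gtrsim1$. By scaling, every cylinder $Q_r(t)$ that is not flat satisfies
$$\int_{t-r^p}^t\int_{rG}(|\nabla u|^p+H^p)\gtrsim r^n .$$
The interval $(-1,0)$ contains at least $r^{-p}/2$ disjoint intervals of length $r^p$. If none of the corresponding cylinders is flat, the set $rG\times(-1,0)$ contributes at least $C^{-1}r^{n-p}\ge C^{-1}$ to \eqref{total}. These sets are disjoint for $r=\lambda^j$, $j\ge0$, so this can happen only for a bounded number of $j$.
\end{proof}

\subsection{Estimates at corners}

Let $0<\eps\le\rho\le\sigma$. We say that $S$ has a \emph{$(\rho,\eps)$-corner} with center $c\in\BB_\sigma$ if there is $z_0\in S$ such that
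\begin{equation}\label{corner}
2\rho|z-z_0|\le\psi_c(z)+\eps\qquad\text{for all }z\in S .
\end{equation}
In that case $(c,\eps',2/\rho)$ is admissible for every $\eps'\in[\eps,\rho]$. The following lemma is purely geometric.

\begin{lemma}\label{convex}
Let $\theta<1$, let $0<\eps\le\rho\le\sigma$, and let $\mu$ be a probability measure on $S$. If $S$ has no $(\rho,\eps)$-corner, there is an admissible triple $(c,\eps,A)$ with $c\in\BB_\sigma$ and
$$A^\theta\mu(K(c,\eps))\le\frac{3N}{\sigma(1-\theta)}\,\rho^{1-\theta}.$$
\end{lemma}

\begin{proof}
Put $A(c)=1+\eps^{-1}\diam K(c,\eps)$. This function is upper semicontinuous, and $(c,\eps,A(c))$ is admissible for $c\in\BB_\sigma$. For $z_0\in S$ let
$$\Sigma(z_0)=\{c\in\BB_\sigma:\psi_c(z_0)\le\eps\}.$$
This set is convex, since $c\mapsto\psi_c(z_0)$ is a maximum of affine functions. Let $d(c)$ be the distance from $c\in\Sigma(z_0)$ to the boundary of $\Sigma(z_0)$. If $|c'-c|\le d(c)$ and $z\in S$, then
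$$-\eps\le\psi_{c'}(z)-\psi_{c'}(z_0)=\psi_c(z)-\psi_c(z_0)+2(c'-c)\cdot(z-z_0).$$
Minimizing over $c'$ gives
$$2d(c)|z-z_0|\le\psi_c(z)+\eps\qquad\text{for all }z\in S .$$
Consequently $A(c)\le3/d(c)$. Also $d(c)<\rho$, since there is no corner.

The level sets of $d$ are boundaries of convex subsets of $\BB_\sigma$, so their area is at most that of $\partial\BB_\sigma$. By the coarea formula,
$$\int_{\Sigma(z_0)}A(c)^\theta\,dc\le3\,\mathcal H^{N-1}(\partial\BB_\sigma)\int_0^\rho t^{-\theta}\,dt=\frac{3N|\BB_\sigma|}{\sigma(1-\theta)}\,\rho^{1-\theta}.$$
Finally, Fubini's theorem gives
$$\int_{\BB_\sigma}A(c)^\theta\mu(K(c,\eps))\,dc=\int_S\int_{\Sigma(z_0)}A(c)^\theta\,dc\,d\mu(z_0).$$
We choose $c$ at which the integrand on the left does not exceed its mean.
\end{proof}

For the rest of this subsection we assume \eqref{corner}, and constants may also depend on $\rho$. They do not depend on $\eps$. Define
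$$P(z)=\psi_c(z)+\eps,\qquad V(z)=P(z)-\rho^2\frac{|z-z_0|^2}{P(z)} .$$
On $S$ we have $\frac34\eps\le\frac34P\le V\le P\le3$, and
\begin{equation}\label{far}
V(z)\ge\rho/2\qquad\text{if }|z-z_0|\ge\tfrac12 .
\end{equation}
Inside integrals and level sets we write $V$ for $V(u)$. The second term in $V$ makes the whole gradient of $u$ appear in the next estimate.

\begin{lemma}\label{super}
Let $\beta\in C^2(0,\infty)$ satisfy $\beta'>0$ and $-t\beta''(t)\ge a_0\beta'(t)$ for some $a_0>0$. For every cutoff function $\eta=\eta(x)$,
$$\int\beta(V)\eta^p\,dx\Big|_{t_1}^{t_2}\ge\frac1C\iint\frac{\beta'(V)}V|\nabla u|^p\eta^p-C\iint\beta'(V)V^{p-1}|\nabla\eta|^p-o(1),$$
where $C$ depends only on $\rho$, $a_0$ and the data. Moreover $|\nabla V|\lesssim|\nabla u|$.
\end{lemma}

\begin{proof}
Fix a point $z\in S$ and put $\omega=(z-z_0)/P$, so that $|\omega|\le1/(2\rho)$. For $\xi\in\R^N$ let $\hat\xi=\xi-(P'\cdot\xi)\omega$. Since $P''=-2I$,
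$$V'=(1+\rho^2|\omega|^2)P'-2\rho^2\omega,\qquad-V''(\xi,\xi)=2(1+\rho^2|\omega|^2)|\xi|^2+\frac{2\rho^2}P|\hat\xi|^2 .$$
From $|P'|\le2(1+\sigma)$ and $2\rho^2|\omega|\le\sigma$ we get $|V'|\le3$ and $b|V'|\le2(1+\rho^2|\omega|^2)$. Furthermore
$$V'\cdot\xi=(1-\rho^2|\omega|^2)P'\cdot\xi-2\rho^2\omega\cdot\hat\xi,$$
so $|P'\cdot\xi|$, and then $|\xi|$, is at most $C(|V'\cdot\xi|+|\hat\xi|)$. For $\Phi=-\beta(V)$ we conclude that
$$\Phi''(\xi,\xi)-b|\Phi'||\xi|^2\ge-\beta''(V)(V'\cdot\xi)^2+\beta'(V)\frac{2\rho^2}P|\hat\xi|^2\ge\frac{\beta'(V)}{CV}|\xi|^2 .$$
The matrix $(wa\nabla u^i\cdot\nabla u^j)_{ij}$ is nonnegative and has trace $\mathcal E$. So the bracket on the left of \eqref{chain} is at least $C^{-1}\beta'(V)V^{-1}|\nabla u|^p-g|\Phi'(u)|$. On the right we use $|wa\nabla(\Phi(u))|\lesssim\beta'(V)|\nabla u|^{p-1}$ and Young's inequality. For fixed $\eps,\rho,\beta$, the derivatives $\Phi',\Phi''$ are bounded on $S$ and $\beta'(V)/V$ is bounded below. Hence, after one more use of Young's inequality, the terms with $F$ and $g$ contribute $o(1)$.
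\end{proof}

We shall use, among others, the bounded functions
\begin{equation}\label{beta}
\beta_{k,\alpha}(t)=\Big(\frac t{t+k}\Big)^\alpha,\qquad\beta_{k,\alpha}'(t)=\frac{\alpha k\,t^{\alpha-1}}{(t+k)^{1+\alpha}},\qquad k>0,\quad0<\alpha<1 .
\end{equation}
They satisfy the hypothesis of Lemma \ref{super} with $a_0=1-\alpha$. In both regimes the first step is to find $k_*,\nu_*>0$, independent of $\eps$, such that
\begin{equation}\label{slice}
|\{V(\cdot,t)\ge k_*\}\cap B_2|\ge\nu_*
\end{equation}
on a suitable time interval. For almost every such $t$ and for $l<k\le k_*$, Poincar\'e's inequality for $(\log(k/V))_+$ then gives
\begin{equation}\label{poin}
\log\frac kl\;|\{V(\cdot,t)\le l\}\cap B_2|\le C(\nu_*)\int_{B_2\cap\{V<k\}}|\nabla\log V|\,dx .
\end{equation}

\begin{lemma}\label{deg}
Let $p>2$, $\rho\in(0,\sigma]$ and $\lambda>0$. There is $\eps\in(0,\rho]$, depending only on $\rho$, $\lambda$ and the data, such that the following holds for small $\delta_0$. If $S$ has a $(\rho,\eps)$-corner with center $c$ and no cylinder $Q_1(t)$ with $-\eps^{2-p}\le t\le0$ is flat, then
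$$\big|\{u\in K(c,\eps)\}\cap(B_1\times(-\eps^{2-p},0))\big|\le\lambda\eps^{2-p}.$$
\end{lemma}

\begin{proof}
Let $-\eps^{2-p}\le t\le0$. Since $Q_1(t)$ is not flat, \eqref{far} provides $t'\in(t-1,t)$ with $|\{V(\cdot,t')\ge\rho/2\}\cap B_1|\ge\nu_0$. Apply Lemma \ref{super} on $(t',t)$ with $\beta=\beta_{k,1/2}$, $k\le\rho$, and with $\eta=1$ on $B_1$, supported in $B_2$. By \eqref{beta},
$$\beta'(V)V^{p-1}\le k(V+k)^{p-3}\lesssim k^{\min\{1,p-2\}},$$
and $\beta(\rho/2)\ge\frac12$. Therefore
$$\int_{B_2}\beta(V(\cdot,t))\,dx\ge\frac{\nu_0}2-Ck^{\min\{1,p-2\}}-o(1)\ge\frac{\nu_0}4$$
for a small $k$ independent of $\eps$. As $\beta(V)\le\min\{1,(V/k)^{1/2}\}$, we obtain \eqref{slice} for all $t\in[-\eps^{2-p},0]$.

Next apply Lemma \ref{super} with $\beta(t)=-t^{2-p}$ and with $\eta=1$ on $B_2$, supported in $B_3$. Since $V\ge\frac34\eps$,
$$\int_{-\eps^{2-p}}^0\int_{B_2}|\nabla\log V|^p\le C\eps^{2-p}.$$
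On $\{u\in K(c,\eps)\}$ we have $V\le2\eps$. By \eqref{poin} and H\"older's inequality, the measure in the statement is at most $C\eps^{2-p}/\log(k_*/(2\eps))$ when $2\eps<k_*$. It remains to take $\eps$ small.
\end{proof}

\begin{lemma}\label{sing}
Let $p<2$, $\theta<1$, $\rho\in(0,\sigma]$ and $\lambda>0$. There are $r\in(0,1]$ and $\eps\in(0,\rho]$, depending only on $\rho$, $\lambda$ and the data, such that the following holds for small $\delta_0$. If $S$ has a $(\rho,\eps)$-corner with center $c$ and $Q_r$ is not flat, then for some $\eps'\in[\eps,\rho]$
$$\big|\{u\in K(c,\eps')\}\cap(B_1\times(-(\eps')^{2-p},0))\big|\le\lambda(\eps')^{2-p}.$$
\end{lemma}

\begin{proof}
Write $\delta=2-p\in(0,1)$ and note that $\delta\le\theta=n\delta/p$.

\emph{Step 1.} Put $t_*=\nu_0r^p/(2|B_1|)$. Since $Q_r$ is not flat, \eqref{far} provides $t'\in(-r^p,-t_*)$ with $|\{V(\cdot,t')\ge\rho/2\}\cap B_r|\ge\nu_0r^n/2$. Let $\alpha=(1+\theta)/2$ and $\eta=\eta_0^{\alpha/\delta}$, where $\eta_0(x)$ is a cutoff function equal to $1$ on $B_1$ and supported in $B_2$. The function $J(t)=\int V^\alpha\eta^p\,dx$ is continuous, and
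$$J(t')\ge J_0:=\tfrac12\nu_0(\rho/2)^\alpha r^n .$$
We have $|\nabla\eta|^p\lesssim\eta^{p(1-\delta/\alpha)}$. So Lemma \ref{super} with $\beta(t)=t^\alpha$ and H\"older's inequality give
$$J(t_2)\ge J(t_1)-C\int_{t_1}^{t_2}J^{1-\delta/\alpha}\,dt-o(1).$$
Suppose that $J(t_2)\le J_0/2$ for some $t_2\in(t',0]$, and let $t_1$ be the last time in $[t',t_2]$ at which $J=J_0$. Then
$$\frac{J_0}2\le Cr^pJ_0^{1-\delta/\alpha}+o(1)\le Cr^{p(1-\theta/\alpha)}J_0+o(1).$$
Since $\theta<\alpha$, this is false if we fix $r$ small and take $\delta_0$ small. Hence $J\ge J_0/2$ on $[-t_*,0]$. As $V\le3$, we obtain \eqref{slice} on that interval.

\emph{Step 2.} Let $L\ge3$ be an integer with $1/L\le\min\{k_*,t_*,\rho\}$. For $j\ge2$ put
$$\tau_j=L^{-j},\qquad\eps_j=\tau_j^{1/\delta},\qquad k_j=L\eps_j\le1/L,$$
and take $\eps=\eps_{L+1}$. With $\eta=1$ on $B_2$, supported in $B_3$, define
$$I_j=\int\beta_{k_j,\delta}(V(\cdot,-\tau_j))\,\eta^p\,dx\in[0,|B_3|].$$
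The differences $I_{j+1}-I_j$ telescope, so there is $j\in\{2,\dots,L+1\}$ with $I_{j+1}-I_j\le|B_3|/L$. For $\beta=\beta_{k_j,\delta}$ we have $\beta\le\beta_{k_{j+1},\delta}$, and \eqref{beta} gives
$$\beta'(V)V^{p-1}\le k_j^{-\delta},\qquad\frac{\beta'(V)}V\gtrsim k_j^{-\delta}V^{-p}\quad\text{on }\{V<k_j\}.$$
Since $k_j^\delta\le L\tau_j$, Lemma \ref{super} on $(-\tau_j,-\tau_{j+1})$ yields
$$\int_{-\tau_j}^{-\tau_{j+1}}\int_{B_2\cap\{V<k_j\}}|\nabla\log V|^p\le Ck_j^\delta\frac{|B_3|}L+C\tau_j+o(1)\le C\tau_j,$$
with $C$ independent of $L$. On $\{u\in K(c,\eps_j)\}$ we have $V\le2\eps_j$. We use \eqref{poin} on $(-\tau_j,-\tau_{j+1})$ and the trivial bound on $(-\tau_{j+1},0)$ to get
$$\big|\{u\in K(c,\eps_j)\}\cap(B_1\times(-\tau_j,0))\big|\le C\tau_j\Big(\frac1{\log(L/2)}+\frac1L\Big).$$
For large $L$ this is the assertion with $\eps'=\eps_j$.
\end{proof}

\subsection{Reduction of the range}

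\begin{proposition}\label{prop}
Let $p\ne2$ satisfy \eqref{conp}. There exist $R\ge3$ and $\gamma_1,\eps_*,\delta_0\in(0,1)$, depending only on the data, such that under \eqref{big} there is $c\in\BB_{2\sigma}$ with
$$|u-c|^2\le h(c)-\eps_*\qquad\text{a.e. in }Q_{\gamma_1}.$$
\end{proposition}

\begin{proof}
We first note a reduction for $p>2$. It suffices to find $c\in\BB_\sigma$ and a cylinder $B_r\times(t_1,t_2)\subset Q_R$ on which $\psi_c(u)\ge\eps_1$, where $r\le1$, $t_2-t_1$ and $\eps_1$ are bounded below in terms of the data. Indeed, the inequality then holds at time $t_1$ by continuity in $L^2$. After the scaling \eqref{scale}, Lemma \ref{persist} with $T_1=(R/r)^p$ gives the conclusion. In particular, for $p>2$ it suffices by Lemma \ref{flat} to find a flat cylinder whose radius is bounded below. By Lemma \ref{large}, this settles the case $p\ge n$.

Now let $\theta<1$. Fix $\rho\in(0,\sigma]$ such that
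$$|B_1|\frac{3N}{\sigma(1-\theta)}\,\rho^{1-\theta}\le\frac\nu2,$$
and let $\lambda=\frac\nu2(\rho/2)^\theta$. Take $\eps$ from Lemma \ref{deg} if $p>2$, and $r,\eps$ from Lemma \ref{sing} if $p<2$. Fix $R\ge3$ with $R^p\ge\eps^{2-p}+1$. If one of the cylinders named in the relevant lemma is flat, Lemma \ref{flat} finishes the proof. For $p<2$ this is immediate because that cylinder ends at time $0$.

Suppose that none of them is flat. We claim that there is an admissible triple $(c,\eps',A)$, with $c\in\BB_\sigma$ and $\eps'\in[\eps,\rho]$, such that
\begin{equation}\label{light}
\big|\{u\in K(c,\eps')\}\cap(B_1\times(-(\eps')^{2-p},0))\big|\le\frac\nu2A^{-\theta}(\eps')^{2-p}.
\end{equation}
If $S$ has a $(\rho,\eps)$-corner, this follows with $A=2/\rho$ from Lemma \ref{deg} or Lemma \ref{sing}. Otherwise it follows with $\eps'=\eps$ from Lemma \ref{convex}, applied to the image under $u$ of the normalized Lebesgue measure on $B_1\times(-\eps^{2-p},0)$.

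Let $\tau$ be the intrinsic time of this triple. If $p<2$, then $\tau=(\eps')^{2-p}$, and Lemma \ref{degiorgi} with $t_0=0$ gives the conclusion. If $p>2$, then $3^{2-p}\le\tau\le(\eps')^{2-p}$. The time interval in \eqref{light} contains at least $(\eps')^{2-p}/(2\tau)$ disjoint intervals of length $\tau$, and on one of them the hypothesis of Lemma \ref{degiorgi} holds. We conclude by the reduction above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0}]
Let $\gamma_2=\gamma_1/R$. Let $S_j\subset\BB_1$ be the essential range of $u$ on $Q_{\gamma_2^j}$, and let $h_j$ be the corresponding function $h$. On $\BB_1$ these functions are $4$-Lipschitz and satisfy $0\le h_{j+1}\le h_j\le4$.

Suppose that $h_j$ satisfies \eqref{big}. We map $Q_R$ onto $Q_{\gamma_2^j}$ by \eqref{scale} and apply Proposition \ref{prop}. This gives $c\in\BB_{2\sigma}$ with $h_{j+1}(c)\le h_j(c)-\eps_*$. Then $h_j-h_{j+1}\ge\eps_*/2$ within distance $\eps_*/16$ of $c$, so
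$$\int_{\BB_1}h_j-\int_{\BB_1}h_{j+1}\gtrsim\eps_*^{N+1}.$$
Hence \eqref{big} fails for some $j\le j_0$, where $j_0$ depends only on the data. For this $j$, the set $S_j$ lies in a ball of radius $\kappa=\sqrt{1-\sigma^2}$. The theorem follows with $\gamma=\gamma_2^{j_0}$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $r,\omega>0$ and $m\in\R^N$, the map
\begin{equation}\label{intr}
(x,t)\mapsto\frac{u(x_0+rx,\,t_0+\omega^{2-p}r^pt)-m}\omega
\end{equation}
solves a system of the form \eqref{e1}--\eqref{conf} with the same $\Lambda$, and with $b,F,g$ replaced by $\omega b$, $rF/\omega$ and $\omega^{1-p}r^pg$. We may therefore assume that $(x_0,t_0)=(0,0)$, $R=M=1$, $|u|\le1$ and $b<1$.

Take $\gamma,\kappa,\delta_0$ from Theorem \ref{thm0}, and put $\mathcal H=\|H\|_{L^q(Q_1)}$ and $\chi_0=1-\frac{n+p}q>0$. Fix $\lambda\in(0,\gamma\kappa]$ with $\lambda^{\chi_0}\le\kappa^2$, and define
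$$r_0=\Big(\frac{\delta_0}{1+\mathcal H}\Big)^{1/\chi_0},\qquad r_j=\lambda^jr_0,\qquad\omega_j=\kappa^j,\qquad\mathcal Q_j=Q_{r_j}^{\omega_j}(0,0).$$
The choice of $\lambda$ gives $\mathcal Q_{j+1}\subset Q^{\omega_j}_{\gamma r_j}(0,0)$.

We show by induction that $|u-m_j|\le\omega_j$ a.e. in $\mathcal Q_j$ for some $m_j\in\R^N$. This holds for $j=0$. If it holds for $j$, apply \eqref{intr} with $r_j,\omega_j,m_j$. The new solution is bounded by $1$ in $Q_1$ and satisfies \eqref{conf} with the same $b$, since $\omega_j\le1$. The $L^q(Q_1)$ norm of the new function $H$ is at most
$$r_j^{\chi_0}\,\omega_j^{-1-\frac{2-p}q}\,\mathcal H\le(\lambda^{\chi_0}\kappa^{-2})^jr_0^{\chi_0}\mathcal H\le\delta_0 .$$
Theorem \ref{thm0} gives the claim for $j+1$.

Since $\omega_j^{2-p}\ge\omega_j^p$, the cylinder $\mathcal Q_j$ contains $Q_{(\kappa\lambda)^jr_0}$. With $\alpha=\log\kappa/\log(\kappa\lambda)\le\chi_0$ we conclude that
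$$\osc_{Q_r}u\le C(r/r_0)^\alpha\le C(1+\mathcal H)r^\alpha,\qquad0<r\le1 .$$
Scaling back gives the estimate in the theorem. It holds locally uniformly in $(x_0,t_0)$, so $u$ has a locally H\"older continuous representative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1.} We show that $u$ is bounded. For $L>0$ let $k_j=L(2-2^{-j})$ and $X_j=|\{|u|>k_j\}|$. Define $\varphi_j$ on $[0,\infty)$ by
$$\varphi_j(0)=\varphi_j'(0)=0,\qquad\varphi_j''(t)=\min\Big\{1,\frac{(t-k_j)_+}{k_{j+1}-k_j}\Big\}^{p'}.$$
The Hessian of $\Phi(z)=\varphi_j(|z|)$ has eigenvalues $\varphi_j''(|z|)$ and $\varphi_j'(|z|)/|z|$. Since $pp'\ge p'+1$, both lie between $C^{-1}2^{-j}\varphi_j''(|z|)^p$ and $\varphi_j''(|z|)$. The map $\Phi'$ is Lipschitz and vanishes at $0$, so we may test the system with $\Phi'(u)$. By Young's and H\"older's inequalities, the function $W=(|u|-k_{j+1})_+$ satisfies
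$$\sup_t\int_\Omega W^2\,dx+\iint_{\Omega_T}|\nabla W|^p\le C^{j+1}\|F\|_{L^q}^pX_j^{1-p/q}.$$
We have $W\ge2^{-j-2}L$ on $\{|u|>k_{j+2}\}$, and
$$\iint W^{p(n+2)/n}\lesssim\Big(\iint|\nabla W|^p\Big)\Big(\sup_t\int W^2\,dx\Big)^{p/n}.$$
Hence $X_{j+2}\le C^{j+1}L^{-p(n+2)/n}\|F\|_{L^q}^{p(1+p/n)}X_j^{1+\chi}$. For large $L$ this forces $X_j\to0$, and so $|u|\le2L$.

\emph{Step 2.} For $t<0$ put $u=0$, $F=0$ and $a=I$. Since $u(\cdot,0)=0$, the extension is a weak solution. Near the lateral boundary we flatten and reflect, as in \cite{CNZ}. Locally $\Omega=\{x_n>\mathfrak g(x')\}$ with $\mathfrak g$ Lipschitz. The map $y=(x',x_n-\mathfrak g(x'))$ is bi-Lipschitz and preserves volume. Let $\mathcal J$ be its Jacobian matrix. In the new variables $u$ solves \eqref{e1} with the coefficient
$$\tilde a=\Big(\frac{|\nabla_xu|}{|\nabla_yu|}\Big)^{p-2}\mathcal Ja\mathcal J^T\qquad(\tilde a=I\text{ where }\nabla u=0)$$
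and a new datum in $L^q$. The matrix $\tilde a$ is measurable and satisfies \eqref{cona}, with a constant that depends also on the Lipschitz constant of $\mathfrak g$.

Let $\mathcal R$ be the reflection in $\{y_n=0\}$. For $y_n<0$ define
$$u(y,t)=-u(\mathcal Ry,t),\qquad\tilde a(y,t)=\mathcal R\,\tilde a(\mathcal Ry,t)\,\mathcal R,\qquad F(y,t)=-F(\mathcal Ry,t)\,\mathcal R .$$
The extended map has a weak gradient because $u$ has zero trace. Testing it with $\phi$ amounts to testing the original solution with $\phi(y,t)-\phi(\mathcal Ry,t)$, which vanishes on $\{y_n=0\}$. So it is a bounded weak solution across the hyperplane.

Theorem \ref{thm1} with $b=0$ now applies around every point of $\overline\Omega\times[0,T]$. A finite covering completes the proof.
\end{proof}

\end{document}
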